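# Exact Hausdorff and packing measures for the Liouville quantum gravity metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\gamma\in(0,2)$ and let $d$ be the dimension of the $\gamma$-Liouville quantum gravity (LQG) metric. We prove that the LQG area measure is a constant multiple of the Hausdorff measure with gauge $r^d\log\log(1/r)$. It is also a constant multiple of the packing measure with gauge $r^d(\log\log(1/r))^{1-d}$. The main step is to determine both tails of the volume of a metric ball, up to constants in the exponent.

## 1. Introduction

Let $h$ be a whole-plane Gaussian free field (GFF) with average zero on the unit circle. Let $\mu$ be its $\gamma$-LQG area measure [DS] and $D$ its $\gamma$-LQG metric [DDDF, GM]. Write $\mathcal B_r(x)$ for the open $D$-ball and $v_r(x)=\mu(\mathcal B_r(x))$. The Hausdorff dimension of $D$ is a constant $d=d_\gamma>2$ [GP]. We ask whether $\mu$ is a Hausdorff measure for $D$, and with which gauge.

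### Previous results

- Le Gall [LG] proved that the volume measure of the Brownian sphere is a multiple of the Hausdorff measure with gauge $r^4\log\log(1/r)$. This corresponds to $\gamma=\sqrt{8/3}$ [MS]. His proof uses the Brownian snake, which is specific to that value.
- For general $\gamma$, Ang, Falconet and Sun [AFS] proved that ball volumes have all moments and that $v_r(x)=r^{d+o(1)}$ locally uniformly. They note that their method bounds the $n$-th moment by $Cn^{cn^2}$, which gives no exponential moment.
- Gwynne and Sung [GS] recovered $\mu$ as a Minkowski content, that is, as a limit in probability of normalized covering numbers.

To my knowledge, the exact Hausdorff gauge was unknown for every $\gamma\ne\sqrt{8/3}$, and the exact packing gauge was unknown for every $\gamma$.

### New results

For small $r$ put
$$\varphi(r)=r^d\log\log(1/r),\qquad \psi(r)=r^d(\log\log(1/r))^{1-d}.$$
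Let $\mathcal H^\varphi$ be the Hausdorff measure for $D$ with gauge $\varphi$. Let $\mathcal P_0(A)$ be the limit as $\delta\downarrow0$ of $\sup\sum_i\psi(r_i)$, where the supremum is over finite families of disjoint $D$-balls with centres in $A$ and radii $r_i\le\delta$. The packing measure is
$$\mathcal P^\psi(A)=\inf\Big\{\sum_i\mathcal P_0(A_i):A\subset\bigcup_iA_i\Big\}.$$

**Theorem 1.** For every $\gamma\in(0,2)$ there are deterministic $a_\gamma,b_\gamma\in(0,\infty)$ such that almost surely, for all Borel $A\subset\mathbb C$,
$$\mathcal H^\varphi(A)=a_\gamma\,\mu(A),\qquad \mathcal P^\psi(A)=b_\gamma\,\mu(A).$$

**Theorem 2.** There are deterministic $\kappa_+,\kappa_-,c,C\in(0,\infty)$ such that the following hold almost surely.

(i) For $\mu$-a.e. $x$,
$$\limsup_{r\downarrow0}\frac{v_r(x)}{\varphi(r)}=\kappa_+,\qquad \liminf_{r\downarrow0}\frac{v_r(x)}{\psi(r)}=\kappa_-.$$

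(ii) For every compact $K$, all sufficiently small $r$ and all $x\in K$,
$$c\,r^d(\log(1/r))^{1-d}\le v_r(x)\le C\,r^d\log(1/r).$$

**Theorem 3.** Let $V$ be the volume of the unit metric ball about the root of a $\gamma$-quantum cone. There are $c,C>0$ such that for all large $t$,
$$e^{-Ct}\le \mathbb P(V>t)\le e^{-ct},\qquad e^{-Ct}\le \mathbb P(V<t^{1-d})\le e^{-ct}.$$

When $d=4$, the logarithmic exponents in Theorem 2(ii) are $-3$ and $1$. For comparison, [AKKM, Theorem 4.1] has $-6-\varepsilon$ and $8+\varepsilon$ for the Brownian sphere.

### Method

We use the idea by which Holden and Yuan [HY] found the exact variation of SLE. Forcing $N$ consecutive steps to be atypical costs $e^{-\Theta(N)}$, and scaling converts this into a sharp tail with exponent $1/(d-1)$. Sharp tails give a law of the iterated logarithm. A covering argument and a zero-one law then recover the natural measure.

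Their steps come from the domain Markov property of the curve. Ours are planar regions at different scales, decoupled by a Gaussian Hölder inequality. A chain of $N$ regions gives a ball with $v_r\asymp N^{1-d}r^d$. A binary tree of $N$ regions gives a ball with $v_r\asymp Nr^d$. Section 5 constructs both at cost $e^{-O(N)}$, and Sections 3 and 4 show that this cost is optimal.

The use of point clusters and annulus crossings in Section 3 goes back to [AFS]. The covering arguments follow the classical scheme of Rogers–Taylor and Taylor–Tricot, as in [LG, Du]. The Hausdorff gauge problem for SLE was recently solved in [OA, Z]; we do not use those results.

## 2. Preliminaries

Constants $c,C>0$ are deterministic and may change from line to line. We write $B(x,\rho)$ and $A(x;a,b)$ for open Euclidean discs and annuli. Set
$$Q=\tfrac2\gamma+\tfrac\gamma2,\qquad \xi=\gamma/d,\qquad U=B(0,\tfrac1{40}),\qquad U'=B(0,\tfrac1{20}).$$
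Let $h_\rho(x)$ be the circle average, and put $W(x,\rho)=h_\rho(x)+Q\log\rho$. Let $\operatorname{cr}(A)$ be the $D$-distance between the boundary circles of an annulus $A$. Let $\Delta(K;O)$ be the diameter of $K$ in the internal metric of an open set $O\supset K$.

The covariance of $h$ is $G(x,w)=\log\frac{(|x|\vee1)(|w|\vee1)}{|x-w|}$. Hence, if $a<b$ and $B(x,b)\subset B(0,1)$,
$$\operatorname{Cov}(h_a(x)-h_b(x),h(w))=\log\frac{|w-x|\vee b}{|w-x|\vee a},\qquad \operatorname{Cov}(h_b(x),h(w))=\log\frac1b\ \text{ for } |w-x|\le b.\tag{1}$$

We use the following known facts.

**(F1)** [DS, GM] The metric $D$ is a length metric inducing the Euclidean topology, and $\mu$ is an atomless Radon measure of full support. On an open set $O$, the measure and the internal metric are determined by $h|_O$. Almost surely, for every continuous $f$, adding $f$ to $h$ multiplies $\mu$ by $e^{\gamma f}$ and the length element by $e^{\xi f}$ (Weyl scaling). For fixed $x,\rho$, the field $h(x+\rho\,\cdot)-h_\rho(x)$ has the law of $h$. Its metric and measure are the pullbacks of $e^{-\xi W(x,\rho)}D$ and $e^{-\gamma W(x,\rho)}\mu$.

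**(F2)** [DFGPS, Theorems 1.8, 1.9; RV, Theorems 2.11, 2.12] Let $K\subset O$ be compact and connected with nonempty interior. Then $\Delta(K;O)$ and $\mu(K)$ have all negative moments and a moment of some order greater than one. For a fixed annulus, $\operatorname{cr}(A)$ has moments of all real orders.

**(F3)** [DFGPS, Theorem 1.7; AFS, Theorem 1.1] There is $\chi>0$ such that almost surely, on each compact set, $D(x,y)/|x-y|^\chi$ is bounded and $\inf_xv_r(x)\ge r^{d+1}$ for all small $r$.

**(F4)** [HS, Lemma 2.2] The germ $\sigma$-field of $h$ modulo additive constants at a fixed point is trivial.

**(F5)** [DS; DFGPS, Theorem 1.10] Put $h^z=h+\gamma G(z,\cdot)$. Its metric and measure are given by Weyl scaling, and $z$ is at finite distance because $\gamma<Q$. For $F\ge0$,
$$\mathbb E\int_UF(h,z)\,\mu(dz)=\int_U\mathbb EF(h^z,z)\,dz.$$

### Decoupling

A *collared domain* is a disc $B(x,R)$ with finitely many disjoint closed subdiscs $\overline B(x_i,r_i)$ removed, possibly none. We require that the collars $A(x;R/2,R)$ and $A(x_i;r_i,2r_i)$ lie in the domain, and that no point lies in more than two collars. In particular, $A(x;a,b)$ is collared whenever $b\ge2a$.

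**Lemma 4.** For each $m$ there is $q\ge1$ with the following property. Let $\Omega_1,\dots,\Omega_n$ be collared domains covering each point at most $m$ times. Let $F_i\ge0$ be determined by $h|_{\Omega_i}$ modulo constants. Then
$$\mathbb E\prod_iF_i\le\prod_i\|F_i\|_q.$$

*Proof.* Let $g\in C_c^\infty(\mathbb C)$. Extend $g|_{\Omega_i}$ across each boundary circle by inversion, and use a cutoff to interpolate to the mean of $g$ on the corresponding collar. By the Poincaré inequality on the collars, the resulting function $g_i$ satisfies $\int_{\mathbb C}|\nabla g_i|^2\le C\int_{\Omega_i}|\nabla g|^2$ with a universal $C$.

For a test function $\tau$ of integral zero, $\operatorname{Var}(h,\tau)=\sup_g(g,\tau)^2/\|g\|_\nabla^2$, where $\|\cdot\|_\nabla$ is the Dirichlet norm. If $\tau_i\in C_c^\infty(\Omega_i)$ have integral zero, Cauchy–Schwarz gives
$$\Big(g,\sum_i\tau_i\Big)^2=\Big(\sum_i(g_i,\tau_i)\Big)^2\le Cm\|g\|_\nabla^2\sum_i\operatorname{Var}(h,\tau_i).$$
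Thus $\operatorname{Var}\sum_i(h,\tau_i)\le q\sum_i\operatorname{Var}(h,\tau_i)$ with $q=Cm$.

By [CDP, Theorem 1(i)], if the covariance matrix of jointly Gaussian centred vectors $X_i$ is at most $q$ times its block diagonal, then $\mathbb E\prod f_i(X_i)\le\prod\|f_i(X_i)\|_q$ for all $f_i\ge0$. Apply this to the conditional expectations of the $F_i$ given finitely many test functions. Jensen's inequality, martingale convergence and Fatou's lemma finish the proof. ∎

### Small discs around a typical point

For $z\in U$, the function $G(z,\cdot)$ has bounded oscillation on sets whose diameter is at most a fixed multiple of their distance to $z$. On such sets the scaled bounds from (F1) and (F2) also hold for $h^z$, with $W$ computed from $h^z$.

**Lemma 5.** Use the field $h^z$ with $z\in U$, and let $\rho\le1/2$. Put $K_i=\overline A(z;2^{-i-1}\rho,2^{-i}\rho)$, $O_i=A(z;2^{-i-2}\rho,2^{1-i}\rho)$ and
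$$Y_i=e^{-\xi W(z,\rho)}\Delta(K_i;O_i)+e^{-\gamma W(z,\rho)}\mu(K_i).$$
There is $p\in(0,1)$ such that $\mathbb E(\sum_{i\ge N}Y_i)^p\le Ce^{-cN}$ for all $N\ge0$, uniformly in $z$ and $\rho$.

The sum bounds both the normalized $D$-diameter and the normalized mass of $\overline B(z,2^{-N}\rho)$.

*Proof.* The increment $W(z,2^{-i}\rho)-W(z,\rho)$ is Gaussian with mean $-(Q-\gamma)i\log2$ and variance $i\log2$. For small $p$, (F2) and Cauchy–Schwarz therefore give $\mathbb EY_i^p\le Ce^{-ci}$. Now use $(\sum Y_i)^p\le\sum Y_i^p$. ∎

## 3. Large volumes are exponentially unlikely

**Proposition 6.** For $n\ge2$ and $r\le1/2$,
$$\mathcal M_n(r):=\mathbb E\,\mu^{\otimes n}\{\mathbf z\in(U')^n:D(z_i,z_j)\le r\text{ for all }i,j\}\le C^nn!\,r^{d(n-1)}\log(1/r).$$
Consequently, for $r\le1/4$,
$$\mathbb E\int_U\exp\big(c\,r^{-d}\mu(\mathcal B_r(z)\cap U')\big)\,\mu(dz)\le C\log(1/r).\tag{2}$$

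The bound (2) follows by expanding the exponential, since the $k$-th power of the mass contributes at most $\mathcal M_{k+1}(2r)$. We now prove the moment bound.

### 3.1 Clusters

Let $Z=\{z_1,\dots,z_n\}$ consist of distinct points. For nonempty $I\subset Z$, let $\rho_I$ be its Euclidean diameter and $x_I$ its point of least index. Put $R_I=\operatorname{dist}(I,Z\setminus I)$, with $R_Z=\infty$. Call $I$ a *cluster* if $100\rho_I\le R_I$.

Two clusters are nested or disjoint, since otherwise $R_I\le\rho_{I'}$ and $R_{I'}\le\rho_I$. So the clusters form a tree whose root is $Z$ and whose leaves are the singletons. The letter $P$ always denotes a non-singleton cluster. Its $m_P\ge2$ children partition it, and $\sum_Pm_P\le2n$.

Let $Y_P=\{x_I:I\text{ a child of }P\}$. For a child $I$, let $r_I$ be the distance from $x_I$ to the rest of $Y_P$. By considering the child nearest to $I$, we get
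$$R_I\le r_I\le\min(2R_I,\rho_P).$$

**Lemma 7.** Let $I$ be a child of $P$, and let $r_I\le s\le4\rho_P$. Then some $y\in Y_P$ satisfies $s/1000\le|y-x_I|\le s$. In particular,
$$\log(\rho_P/R_I)\le Cm_P.\tag{3}$$

*Proof.* Suppose there is no such $y$. Let $I'$ be the union of the children whose representatives lie in $B(x_I,s/1000)$. There are at least two of these, because $r_I\le s$. Each therefore has diameter at most $s/50000$, so $I'\subset B(x_I,s/900)$.

Any other child has a representative $y$ with $|y-x_I|>s$, and has diameter at most $|y-x_I|/100$. Also $R_P\ge25s$. Hence $\rho_{I'}\le s/450<\rho_P$ and $R_{I'}\ge0.98s$. So $I'$ is a cluster strictly between $I$ and $P$, a contradiction.

The values $s=2000^{-i}\rho_P\ge r_I$ yield distinct points of $Y_P$. This gives (3). ∎

Fix $\alpha$ with $\gamma<\alpha<\min(2\gamma,4/\gamma)$. Then
$$\theta:=\alpha Q-\tfrac{\alpha^2}2-2=\tfrac12(\alpha-\gamma)(\tfrac4\gamma-\alpha)>0.$$
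Define
$$g(Z)=\prod_{i=1}^nR_{\{z_i\}}^{-2}\prod_{P\ne Z}(\rho_P/R_P)^{2+\theta}.$$
With $z_1=0$, the measure $\rho_Z^2\,g(Z)\,dz_2\cdots dz_n$ is dilation invariant. Its image under $Z\mapsto\rho_Z$ is therefore $J_n\,d\rho/\rho$ for some $J_n\in[0,\infty]$. Set $J_1=1$.

**Lemma 8.** $J_n\le C^nn!$.

*Proof.* Let $\mathcal Y_m$ be the set of tuples $(y_1=0,y_2,\dots,y_m)$ that occur as $Y_Z$ for some $Z$ with $\rho_Z\in[1,2]$. Write $r_i$ for the nearest-neighbour distance of $y_i$. We first show that
$$\int_{\mathcal Y_m}\prod_{i=1}^mr_i^{-2}\,dy_2\cdots dy_m\le C^mm!.\tag{4}$$

Let $S_i$ be the half-open dyadic square containing $y_i$ with side in $(r_i/4,r_i/2]$. Let $\mathcal T$ be the forest of all dyadic squares of side at most $1$ that contain some $S_i$. We claim that $|\mathcal T|\le Cm$.

Reorder the points as $u_1=0,u_2,\dots$, so that $u_k$ maximizes the distance $\lambda_k$ to the earlier points. Put $\lambda_1=\infty$. For each $t>0$, every $y_i$ is at distance less than $t$ from $\{u_k:\lambda_k\ge t\}$.

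A square $S\in\mathcal T$ of side $\sigma$ contains some $y_i$ with $r_i<4\sigma$. Lemma 7 gives $y_j$ with $\sigma/250\le|y_i-y_j|\le4\sigma$. Approximate $y_i$ and $y_j$ as above with $t=\sigma/500$. The two approximating points are distinct. The later one, $u_k$, satisfies
$$\sigma/500\le\lambda_k\le5\sigma,\qquad \operatorname{dist}(u_k,S)\le5\sigma.$$
For each $k$, only boundedly many dyadic squares satisfy these conditions. This proves the claim.

The roots of $\mathcal T$ lie among 25 fixed unit squares, and each square has four children. So there are at most $C^m$ possible forests. For each of them there are at most $(Cm)^m$ choices of $(S_1,\dots,S_m)$. Given this choice, each $y_i$ with $i\ge2$ contributes at most $1$ to the integral. Finally $r_1^{-2}\le C^m$ by (3). This proves (4).

Now fix the partition of the indices into the children of $Z$, with sizes $n_1,\dots,n_m$. Use as coordinates the representatives and the offsets of the other points from their representatives. The Jacobian is $1$.

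The proper subclusters of a child $I$, and their separations, are the same whether computed in $I$ or in $Z$. So a non-singleton child contributes the factor $g(I)(\rho_I/R_I)^{2+\theta}$ to $g(Z)$. Since $R_I\ge r_I/2$ and $\rho_I\le r_I$, integrating this factor over the offsets gives at most
$$(r_I/2)^{-2-\theta}J_{|I|}\int_0^{r_I}\rho^{\theta-1}\,d\rho= CJ_{|I|}\,r_I^{-2}.$$
A singleton child contributes at most $4r_I^{-2}$.

Apply (4) and sum over partitions. The factor $m!$ turns unordered partitions into ordered ones, so
$$\frac{J_n}{n!}\le\sum_{m\ge2}C^m\sum_{n_1+\dots+n_m=n}\ \prod_{i=1}^m\frac{J_{n_i}}{n_i!}.$$
Iterating bounds $J_n/n!$ by the sum of $C^{\#\text{edges}}$ over plane trees with $n$ leaves and no vertex having exactly one child. These trees have at most $2n-2$ edges, so there are at most $16^n$ of them. ∎

### 3.2 Proof of Proposition 6

Fix $Z\subset U'$. For clusters $I\ne Z$ and non-singleton clusters $P$, define
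$$W_I^+=W(x_I,R_I/4),\qquad W_P^-=W(x_P,4\rho_P),\qquad A_I=A(x_I;R_I/4,R_I/2),$$
$$\Omega_P=B(x_P,4\rho_P)\setminus\bigcup_{I\text{ child of }P}\overline B(x_I,R_I/4).$$
For $P\ne Z$, call $A(x_P;4\rho_P,R_P/4)$ the *neck* of $P$.

The discs $B(x_I,R_I/2)$ of disjoint clusters are disjoint. If $I\subsetneq P$, then $B(x_I,R_I/2)\subset B(x_P,2\rho_P)$. Hence each $\Omega_P$ is collared, and all the domains $\Omega_P$ and all the necks are pairwise disjoint. They lie in $B(x_Z,4\rho_Z)\subset B(0,1)$.

The annulus $A_I$ separates $I$ from $Z\setminus I$. So if $Z$ has $D$-diameter at most $r$, then the event
$$E_Z=\{\operatorname{cr}(A_I)\le r\text{ for all clusters }I\ne Z\}$$
occurs. This event depends only on $h$ outside the discs $B(z_i,R_{\{z_i\}}/4)$. Therefore
$$\mathcal M_n(r)\le\mathbb E\int_{(U')^n}\mathbf 1_{E_Z}\,d\mu^{\otimes n}=\int_{(U')^n}\mathbb E\Big[\mathbf 1_{E_Z}\prod_i(R_{\{z_i\}}/4)^{-2}e^{\gamma W^+_{\{z_i\}}}\Big]\,d\mathbf z.\tag{5}$$
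Indeed, by the Cameron–Martin formula and the mean value property, both sides of the equality are the integral of $\prod_{i<j}|z_i-z_j|^{-\gamma^2}$ times the probability of $E_Z$ for the field $h+\gamma\sum_iG(z_i,\cdot)$.

We now redistribute the exponents along the cluster tree. Let $\beta\in\{\gamma,\alpha\}$. For $I\ne Z$, put $a_I=\gamma$ if $I$ is a singleton and $a_I=\alpha$ otherwise. Choose two children of each $P$. Give each of them weight $b_I=\alpha/2$ if $P\ne Z$, and $b_I=\beta/2$ if $P=Z$. All other children get $b_I=0$. Then
$$0\le a_I-b_I\le\alpha,\qquad \sum_{I\ne Z}(a_I-b_I)=\gamma n-\beta.$$
With $T_P=\sum_{I\text{ child of }P}b_I(W_I^+-W_P^-)$, we have the identity
$$\gamma\sum_iW^+_{\{z_i\}}=\sum_{I\ne Z}(a_I-b_I)W_I^++\sum_PT_P+\alpha\sum_{P\ne Z}(W_P^--W_P^+)+\beta W_Z^-.$$
Put
$$X_I=1\vee\frac{e^{\xi W_I^+}}{\operatorname{cr}(A_I)},\qquad F_P=e^{T_P}\prod_{I\text{ child of }P}X_I^{\alpha/\xi}.$$
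On $E_Z$ we have $e^{\xi W_I^+}\le rX_I$. Hence
$$\mathbf 1_{E_Z}\prod_ie^{\gamma W^+_{\{z_i\}}}\le r^{(\gamma n-\beta)/\xi}\,e^{\beta W_Z^-}\prod_{P\ne Z}e^{\alpha(W_P^--W_P^+)}\prod_PF_P.\tag{6}$$

Each $F_P$ is determined by $h|_{\Omega_P}$ modulo constants. By (1), the covariance of a neck increment $W_P^--W_P^+$ with $h$ is constant on each side of that neck. The covariance of $W_Z^-$ with $h$ is constant on $B(x_Z,4\rho_Z)$. So these Gaussian variables are independent of each other and of the whole family $(F_P)$. Their exponential moments are
$$\mathbb Ee^{\alpha(W_P^--W_P^+)}=(16\rho_P/R_P)^{2+\theta},\qquad \mathbb Ee^{\beta W_Z^-}=(4\rho_Z)^{\beta Q-\beta^2/2}.$$

For a child $I$ of $P$, the variable $W_I^+-W_P^-$ has negative mean and variance $\log(16\rho_P/R_I)$. By (3), $\|e^{T_P}\|_{2q}\le C^{m_P}$, where $q$ comes from Lemma 4 for disjoint domains. Lemma 4 for the disjoint annuli $A_I$, together with (F2), gives $\|\prod_IX_I^{\alpha/\xi}\|_{2q}\le C^{m_P}$. So $\|F_P\|_q\le C^{m_P}$. Applying Lemma 4 to the domains $\Omega_P$ now gives $\mathbb E\prod_PF_P\le C^n$.

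Take expectations in (6) and choose the better value of $\beta$. Since $\gamma Q-\gamma^2/2=2$, the integrand on the right of (5) is at most
$$C^nr^{d(n-1)}\rho_Z^2\,g(Z)\min\big(1,\ r^{-(\alpha-\gamma)/\xi}\rho_Z^\theta\big).$$
Finally,
$$\int_0^1\min\big(1,r^{-(\alpha-\gamma)/\xi}\rho^\theta\big)\frac{d\rho}\rho\le C\log(1/r),$$
and Lemma 8 completes the proof. ∎

## 4. Small volumes are exponentially unlikely

In Sections 4 and 5 the field is $h^z$, and all constants are uniform in $z\in U$. Put $\ell_k=\ell_k(z)=D(z,\partial B(z,2^{-k}))$.

**Proposition 9.** For integers $k,N\ge1$, with probability at least $1-Ce^{-cN}$,
$$v_r(z)\ge cN^{1-d}r^d\qquad\text{for all }r\in(\ell_{k+1},\ell_k].$$

*Proof.* Tile the open half-plane above $z$ by the closed Whitney boxes $z+2^{-i}([j,j+1]\times[1,2])$, with $i,j\in\mathbb Z$. Two boxes are adjacent if they touch. This graph has bounded degree.

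Let $K_S$ be the union of a box $S$ and its neighbours. Choose a disc $O_S\supset K_S$ with closure in the half-plane, in a fixed position relative to $S$. These discs have bounded overlap. Call $S$ *good* if
$$\Delta(K_S;O_S)^d\le\Lambda\,\mu(\operatorname{int}S),$$
and *bad* otherwise. Since $\xi d=\gamma$, this event depends only on $h|_{O_S}$ modulo constants. Its probability tends to $1$ as $\Lambda\to\infty$, uniformly in $S$. By Lemma 4, given $\eta>0$ we can choose $\Lambda$ so that any $N$ specified boxes are all bad with probability at most $\eta^N$.

Let $\Gamma$ be the column of $N$ boxes with $j=0$ and $k<i\le k+N$. Let $\mathcal C$ consist of $\Gamma$ and all bad boxes joined to $\Gamma$ through bad boxes. If $|\mathcal C|\ge2N$, then some connected family of $2N$ boxes consists of $\Gamma$ and $N$ bad boxes. There are at most $C^N$ such families. For small $\eta$ we get $\mathbb P(|\mathcal C|\ge2N)\le e^{-N}$.

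Suppose $|\mathcal C|<2N$. The union of $\mathcal C$ is a continuum, so its outer boundary is connected. That boundary meets the vertical ray above $z$ at some height at most $2^{-k-N}$, and also at some height at least $2^{-k}$. It is covered by boxes outside $\mathcal C$ that touch $\mathcal C$, and all such boxes are good. Hence there is a chain of distinct adjacent good boxes $S_1,\dots,S_m$ with
$$m\le CN,\qquad S_1\subset B(z,2^{2-k-N}),\qquad S_m\not\subset B(z,2^{-k}).$$

Next, $\ell_{k+1}\ge\operatorname{cr}(A(z;2^{-k-2},2^{-k-1}))$. By Lemma 5 with $\rho=2^{-k}$, (F2) and Markov's inequality, the $D$-diameter of $B(z,2^{2-k-N})$ is at most $\ell_{k+1}/2$, except with probability $Ce^{-cN}$.

Suppose both events hold, and let $r\in(\ell_{k+1},\ell_k]$. Then $S_1$ is within distance $r/2$ of $z$, while $S_m\not\subset\mathcal B_r(z)$. Let $j<m$ be maximal with $S_1,\dots,S_j\subset\mathcal B_r(z)$. Since $S_{j+1}\subset K_{S_j}$, the triangle inequality and Hölder's inequality give
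$$\frac r2\le\sum_{i\le j}\Delta(K_{S_i};O_{S_i})\le\sum_{i\le j}\big(\Lambda\mu(\operatorname{int}S_i)\big)^{1/d}\le(CN)^{1-1/d}\big(\Lambda v_r(z)\big)^{1/d}.\qquad∎$$

## 5. Fat and thin balls occur

**Proposition 10.** For all large integers $M$, with probability at least $1-\exp(-M^{1/5})$ there are $s,s'\in[e^{-CM},e^{-cM}]$ with
$$v_s(z)\ge c\,s^d\log M,\qquad v_{s'}(z)\le C\,(s')^d(\log M)^{1-d}.$$

*Proof.* We run the same argument separately for the first inequality (the *fat* case) and the second (the *thin* case).

**Step 1: geometry.** Let $n=2^k\in(\frac\varepsilon2\log M,\varepsilon\log M]$, where $\varepsilon$ is fixed in Step 4. Put $L=\lfloor\sqrt M\rfloor$ and $J=\lfloor L/3\rfloor$. For $1\le j\le J$ let $\sigma_j=16^{-M-3jL}$. The annuli
$$A_j=A(z;16^{-2L}\sigma_j/2,\ 2\sigma_j)$$
are disjoint, and we call them *blocks*. We describe a construction in block $j$, mostly omitting $j$ from the notation.

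Define discs $B_u=B(x_u,\rho_u)$ indexed by binary words, by
$$B_\emptyset=B(z,\sigma_j),\qquad B_{u0}=B(x_u,\rho_u/16),\qquad B_{u1}=B(x_u+\rho_u/2,\rho_u/16).$$
Write $aB_u$ for a concentric dilate, $u\preceq v$ if $u$ is a prefix of $v$, and $v^-$ for the parent of $v$. Choose a tree $T$, a slope $b$ and a distinguished leaf $o$ as follows.

- *Fat case:* $T=\{\emptyset,0\}\cup\{1w:|w|\le k\}$, $b=1$ and $o=0$. There are $n$ other leaves.
- *Thin case:* $T=\{0^i:0\le i\le n\}$, $b=0$ and $o=0^n$.

For $u\in T\setminus\{o\}$, with unions over the children $v$ of $u$ in $T$, put
$$K_u=\overline B_u\setminus\bigcup_vB_v,\qquad O_u=2B_u\setminus\bigcup_v\tfrac34\overline B_v.$$
These pairs have finitely many shapes up to similarity, and $G(z,\cdot)$ has bounded oscillation on each $O_u$. For the distinguished leaf put
$$K_o=\overline A(z;16^{-L}\rho_o,\rho_o),\qquad O_o=A(z;16^{-L}\rho_o/2,2\rho_o).$$
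All the $O_u$ lie in $A_j$, and $K_v$ meets $K_{v^-}$.

**Step 2: independent coordinates.** For $v\in T\setminus\{\emptyset\}$, let $f_v$ equal $1$ on $B_v$, equal $0$ outside $2B_v$, and be harmonic in between. Put $\zeta_v=h_{\rho_v}(x_v)-h_{2\rho_v}(x_v)$, using the centred field $h$.

The rings $2B_v\setminus B_v$ of all blocks are disjoint. By (1), the $\zeta_v$ are independent $N(0,\log2)$ variables, and they are independent of
$$h^\circ=h-\sum_{\text{all blocks}}\ \sum_v\zeta_vf_v.$$

Let $W_u=W(x_u,\rho_u)$, computed for $h^z$. In block $j$ define
$$t_v=b-(W_v-W_{v^-}),\qquad y_v=t_v+\zeta_v,\qquad h^*=h^z+\sum_{v\in T\setminus\{\emptyset\}}t_vf_v.$$
Adding $f_w$ to the field raises $W_v-W_{v^-}$ by $1$ if $w=v$ and leaves it unchanged otherwise. This has two consequences. First, each $y_v$ is a function of $h^\circ$. Second, the field $h^*$ has the exact profile $W_u^*=W_\emptyset+b|u|$.

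The functions $f_w$ of other blocks are constant on $A_j$. So on $A_j$, modulo constants,
$$h^*=h^\circ+\gamma G(z,\cdot)+\sum_vy_vf_v.$$
Thus $(y_v)$ and $h^*|_{A_j}$ modulo constants are functions of $h^\circ$. By their definitions, they are also functions of $h|_{A_j}$ modulo constants.

**Step 3: prepared blocks.** Using the metric and measure of $h^*$, set
$$\Delta_u=e^{-\xi W_u^*}\Delta(K_u;O_u),\qquad m_u=e^{-\gamma W_u^*}\mu(K_u),\qquad \delta_u=e^{-\xi W_u^*}\operatorname{cr}\big(A(x_u;\tfrac34\rho_u,\rho_u)\big).$$
The $t_v$ are Gaussian with bounded means and variances. With $t_\emptyset=0$, on $O_u$ we have
$$|h^*-h^z-(W_u^*-W_u)|\le|t_u|+\sum_{v\text{ child of }u}|t_v|.$$
By (F2), Lemma 5 and Hölder's inequality, there is $p'>0$ such that, uniformly in $n$ and $M$,
$$\mathbb E[\Delta_u+m_u+m_u^{-1}+\delta_u^{-1}]\le C\ \ (u\ne o),\qquad \mathbb E(\Delta_o+m_o)^{p'}\le C,\qquad \mathbb Ey_v^2\le C.$$

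Call the block *prepared* if $\sum_vy_v^2\le\Lambda n$, $\Delta_o+m_o\le\Lambda$, and
$$\sum_{\text{leaves }v\ne o}\Big(m_v^{-1}+\sum_{u\preceq v}e^{-\xi(|v|-|u|)}\Delta_u\Big)\le\Lambda n\quad\text{(fat case)},\tag{7}$$
$$\sum_{u\ne o}(m_u+\delta_u^{-1})\le\Lambda n\quad\text{(thin case)}.\tag{8}$$
Prepared blocks play the role of the "nice" configurations in [HY].

By Markov's inequality, the probability of being unprepared is at most $\eta(\Lambda)$, where $\eta(\Lambda)\to0$ as $\Lambda\to\infty$. By Lemma 4, at least half the blocks are unprepared with probability at most $2^J\eta(\Lambda)^{J/(2q)}$. Fix $\Lambda$ so that this is at most $2^{-J}$.

**Step 4: forcing the profile.** Call the block *steered* if
$$\Big|\sum_{u\preceq v}t_u\Big|\le1\qquad\text{for all }v\in T.$$
In that case $|h^*-h^z|\le1$ everywhere, because each value of $\sum t_vf_v$ is a convex combination of two such partial sums.

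Given $h^\circ$, the variables $t_v=y_v-\zeta_v$ of all blocks are independent, with laws $N(y_v,\log2)$. The map from $(t_v)$ to its partial sums has determinant $1$. So the steered region has volume $2^{|T|-1}$, and on it $|t_v|\le2$. Since $|T|\le2n+1$, a prepared block is steered with conditional probability at least
$$\exp\Big(-C\sum_v(1+y_v^2)\Big)\ge e^{-C_1n},$$
where $C_1$ does not depend on $\varepsilon$. Take $\varepsilon=1/(4C_1)$, so that this is at least $M^{-1/4}$.

Preparedness is determined by $h^\circ$. Hence some block is both prepared and steered, except with probability
$$2^{-J}+(1-M^{-1/4})^{J/2}\le Ce^{-cM^{1/4}}.$$

**Step 5: volumes.** Except with probability $CJe^{-cL}$, every block has the following two properties for $h^z$.

- The disc $\overline B(z,16^{-L}\sigma_j)$ has $D$-diameter at most $e^{\xi W_\emptyset}$ and mass at most $e^{\gamma W_\emptyset}$. This follows from Lemma 5.
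- $W_\emptyset\in[-CM,-cM]$. Indeed, $W_\emptyset$ is Gaussian with mean $(Q-\gamma)\log\sigma_j$ and variance $\log(1/\sigma_j)\asymp M$.

Assume these hold, and take a prepared and steered block. Lengths for $h^z$ and $h^*$ agree within a factor $e^\xi$, and masses within a factor $e^\gamma$.

In the fat case put $\lambda=e^{\xi(W_\emptyset+k+1)}$. At least $n/2$ leaves $v$ have summand at most $2\Lambda$ in (7). Their discs $K_v$ are disjoint, and each has mass at least $e^{-\gamma}\lambda^d/(2\Lambda)$. We can travel from $z$ through the inner disc, then $K_o$, then the sets $K_u$ with $u\preceq v$. This shows that each of these discs lies in $\mathcal B_s(z)$ for $s=(3\Lambda e^\xi+2)\lambda$. So $v_s(z)\ge cns^d$.

In the thin case put $\lambda=e^{\xi W_\emptyset}$. By (8) and Cauchy–Schwarz, $\sum_{u\ne o}\delta_u\ge n/\Lambda$. A path from $z$ to $\partial B_\emptyset$ crosses all the corresponding disjoint annuli. Thus $\mathcal B_{s'}(z)\subset B_\emptyset$ for $s'=e^{-\xi}n\lambda/\Lambda$. The sets $K_u$ and the inner disc cover $B_\emptyset$, so
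$$v_{s'}(z)\le\mu(B_\emptyset)\le Cn\lambda^d\le Cn^{1-d}(s')^d.$$

Since $n\asymp\log M$, the radii lie in the required range. The failure probabilities sum to at most $\exp(-M^{1/5})$ for large $M$. ∎

## 6. Proofs of Theorems 1 and 2

Both gauges are regularly varying with index $d$. Adding a constant $a$ to $h$ therefore multiplies each of $\mu$, $\mathcal H^\varphi$, $\mathcal P_0$ and $\mathcal P^\psi$ by $e^{\gamma a}$. It also preserves the limits in Theorem 2(i), and the bounds in Theorem 2(ii) up to a factor $1+o(1)$. By translation invariance modulo constants, it suffices to work in $U$.

### 6.1 Volume bounds

Fix an integer $A>1/\chi$. By (F1) and (F3), almost surely for all large $j$ and all $z\in U$,
$$\mathcal B_{2^{-j}}(z)\subset U',\qquad \ell_{Aj}(z)<2^{-j}\le\ell_1(z).\tag{9}$$
Define
$$E_j(N)=\{z\in U:2^{jd}v_{2^{-j}}(z)\notin[cN^{1-d},N]\},$$
with $c$ as in Proposition 9. Use (2) for the upper end. For the lower end use (F5) and Proposition 9, summed over $k<Aj$. The points of $E_j(N)$ satisfying (9) then have expected measure at most $Cje^{-cN}$. By Markov's inequality and Borel–Cantelli, for any deterministic positive integers $N_j$, almost surely
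$$\mu(E_j(N_j))\le j^3e^{-cN_j}\qquad\text{for all large }j.\tag{10}$$

First take $N_j=aj$, with $a$ an integer so large that the right side of (10) is eventually below $2^{-j(d+2)}$. Let $K\subset U$ be compact. By (F3), for large $j$ every ball $\mathcal B_{2^{-j-1}}(x)$ with $x\in K$ contains a point $y\in U\setminus E_j(N_j)$. Then
$$v_{2^{-j-1}}(x)\le v_{2^{-j}}(y)\le v_{2^{1-j}}(x).$$
This proves Theorem 2(ii).

Next take $N_j=\lceil a\log j\rceil$ with $a$ large, and write $E_j=E_j(N_j)$. Then almost surely, for large $j$,
$$\mu(E_j)\le j^{-d-2}.\tag{11}$$
Let $H_M$ be the set of $z\in U$ at which the conclusion of Proposition 10 fails. By (F5), Markov's inequality and Borel–Cantelli, almost surely for large $M$,
$$\mu(H_M)\le M^2\exp(-M^{1/5}).\tag{12}$$
Thus $\mu$-a.e. $z$ lies in only finitely many $E_j$ and $H_M$. At such points both limits in Theorem 2(i) lie in $[c,C]$.

For the field $h^z$, these limits depend only on the germ of $h$ at $z$ modulo constants. By (F4) they are deterministic. They do not depend on $z$, by translation invariance and because $h^z=h-\gamma\log|\cdot-z|$ near $z$. Now (F5) gives Theorem 2(i).

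### 6.2 The Hausdorff measure is comparable to $\mu$

Let $S\subset U$ be Borel. Let $S_\delta$ be the set of $x\in S$ such that $v_r(x)\le2\kappa_+\varphi(r)$ for all $r\le2\delta$. A set of diameter $s\le\delta$ that meets $S_\delta$ has mass at most $C\varphi(s)$. So $\mu(S_\delta)\le C\mathcal H^\varphi(S)$. Letting $\delta\downarrow0$ gives $\mu(S)\le C\mathcal H^\varphi(S)$.

For the converse, choose $c_1,C_2$ so that for large $M$, every $y\in U\setminus H_M$ has a radius $s\in[e^{-C_2M},e^{-cM}]$ with $v_s(y)\ge c_1\varphi(s)$. Let $\mathcal G$ be the set of $x\in U$ for which $v_{2s}(x)\ge c_1\varphi(s)$ holds for arbitrarily small $s$.

Apply the $5r$-covering lemma to these balls inside an open set $O\supset S$. This gives $\mathcal H^\varphi(S\cap\mathcal G)\le C\mu(O)$, and hence $\mathcal H^\varphi(S\cap\mathcal G)\le C\mu(S)$.

It remains to show that $\mathcal H^\varphi(U\setminus\mathcal G)=0$. This set is a countable union of sets of the form
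$$F=\{x\in K:v_{2s}(x)<c_1\varphi(s)\text{ for all }s\le s_0\},$$
with $K\subset U$ compact. Put $r=e^{-C_2M}$. If $x\in F$ and $y\in\mathcal B_r(x)$, then $v_s(y)\le v_{2s}(x)$ for all $s\ge r$. So $\mathcal B_r(x)\subset H_M$ when $M$ is large.

By Theorem 2(ii), a maximal $2r$-separated subset of $F$ therefore has at most $C\mu(H_M)r^{-d}M^{d-1}$ points. The balls of radius $2r$ about them cover $F$. The total $\varphi$-cost of this cover is at most $C\mu(H_M)M^{d-1}\log M$, which tends to $0$ by (12).

We conclude that $c\mu\le\mathcal H^\varphi\le C\mu$ on $U$.

### 6.3 The packing measure is comparable to $\mu$

Let $S$ be any set of points at which $\liminf v_r/\psi(r)=\kappa_-$. Each $x\in S$ has arbitrarily small radii with $v_{5r}(x)\le C\psi(r)$. By the $5r$-covering lemma, the outer $\mu$-measure of $S$ is at most $C\mathcal P_0(S)$. Summing over countable covers gives $\mu\le C\mathcal P^\psi$.

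For the converse, let $K\subset U$ be compact. We claim that all disjoint balls $\mathcal B_{r_i}(x_i)$ with $x_i\in K$ and $r_i\le\delta$ satisfy
$$\sum_i\psi(r_i)\le C\mu\Big(\bigcup_i\mathcal B_{r_i}(x_i)\Big)+o(1)\qquad(\delta\downarrow0),\tag{13}$$
with an error that is uniform over the family.

Group the balls according to the $j$ for which $2^{1-j}\le r_i<2^{2-j}$. If $\mathcal B_{2^{-j}}(x_i)$ contains a point $y\notin E_j$, then $v_{r_i}(x_i)\ge v_{2^{-j}}(y)\ge c\psi(r_i)$. Otherwise $\mathcal B_{2^{-j}}(x_i)\subset E_j$. By (11) and Theorem 2(ii), there are at most $Cj^{-3}2^{jd}$ balls of this second kind. They contribute at most $Cj^{-3}$, which is summable. This proves (13).

It follows that $\mathcal P^\psi(K)\le\mathcal P_0(K)\le C\mu(K)$. Passing to open sets and using outer regularity of $\mu$ gives $\mathcal P^\psi\le C\mu$ on $U$.

### 6.4 The densities are constant

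We first check that both measures of a closed disc $K\subset U$ are measurable functions of the field. For $\mathcal H^\varphi(K)$, it suffices to use finite covers by finite unions of rational discs. For $\mathcal P_0(K)$, it suffices to use rational centres and radii.

Moreover, $\mathcal P^\psi(K)=\mathcal P_0(K)$. To see this, let $K'\subset K$ be compact, let $\varepsilon\in(0,1)$, and consider a packing of $K$. If $D(x_i,K')<\varepsilon r_i$, the $i$-th ball contains a ball of radius $(1-\varepsilon)r_i$ centred in $K'$. Otherwise $\mathcal B_{\varepsilon r_i}(x_i)$ avoids $K'$, and we apply (13) to these smaller balls. This gives
$$\mathcal P_0(K)\le(1-\varepsilon)^{-d}\mathcal P_0(K')+C\varepsilon^{-d}\mu(K\setminus K').$$
The premeasure $\mathcal P_0$ is finitely subadditive and unchanged by taking closures. Given $K=\bigcup_iA_i$, take $K'=\bigcup_{i\le m}\overline{A_i}$. Letting $m\to\infty$ and then $\varepsilon\to0$ gives $\mathcal P_0(K)\le\sum_i\mathcal P_0(A_i)$, as required.

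Let $\nu$ be either measure. By Besicovitch differentiation in the Euclidean plane, $\nu=\Theta\mu$ on $U$, where
$$\Theta(z)=\limsup_{k\to\infty}\frac{\nu(\overline B(z,2^{-k}))}{\mu(\overline B(z,2^{-k}))}.$$
Evaluate the numerators by the countable formulas above. They use only arbitrarily small distances, so they depend only on the internal metric near $z$. The ratio is unchanged by adding a constant to the field.

As in Section 6.1, (F4) and translation invariance show that for the field $h^z$, the value $\Theta(z)$ is a constant independent of $z$. By (F5), $\Theta$ equals this constant $\mu$-a.e. Sections 6.2 and 6.3 show that it is positive and finite. This proves Theorem 1. ∎

**Remark.** By Weyl scaling and regular variation, adding a continuous function $f$ to the field multiplies all three measures by $e^{\gamma f}$. Theorem 1 therefore extends to fields that, away from finitely many points, are locally absolutely continuous with respect to a GFF plus a continuous function. This includes quantum cones and spheres. In particular, by [MS], the volume measure of the Brownian sphere is a multiple of the packing measure with gauge $r^4(\log\log(1/r))^{-3}$.

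## 7. Proof of Theorem 3

We use two properties of the $\gamma$-quantum cone [DMS, Section 4.3; GS, Section 2]. In the circle average embedding, its field on the unit disc has the law of $h-\gamma\log|\cdot|$. As a pointed metric measure space, its law is invariant under $(D,\mu)\mapsto(\lambda D,\lambda^d\mu)$. Let $V_r$ be $r^{-d}$ times the volume of the ball of radius $r$ about its root. Then each $V_r$ has the law of $V$.

Take $z$ uniform in $U$ and independent of $h$. On $B(0,1/2)$, the field $h^z(z+\cdot)-h_1(z)$ has the law of the cone field. We can therefore couple $h^z$ with the cone so that, with $\Xi=e^{-\xi h_1(z)}$,
$$r^{-d}v_r(z)=V_{\Xi r}\qquad\text{for all }r\le\ell_6(z).$$
For these radii, $\mathcal B_r(z)\subset U'$.

*Upper bounds.* Let $A$ be a large constant. By Gaussian tails, (F2) and Lemma 5, except with probability $Ce^{-ct}$ we have
$$|\log\Xi|\le t,\qquad \ell_6\ge e^{-t},\qquad \ell_{\lceil At\rceil}<e^{-5t}.$$
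Apply (2) and (F5) at each dyadic $r\in[e^{-5t},e^{-t}]$. Apply Proposition 9 with $N=\lceil t\rceil$ for each $k\le\lceil At\rceil$. By monotonicity between dyadic radii,
$$\mathbb P\big(V_{e^{-3t}}\notin[ct^{1-d},2^dt]\big)\le Ct^2e^{-ct}.$$
Rescaling $t$ gives both upper bounds.

*Lower bounds.* By Proposition 10 and the coupling, for large $M$ the following holds with probability at least $1/2$: among the $O(M)$ dyadic radii in $[e^{-CM},1]$, one has $V_r\ge c\log M$ and one has $V_r\le C(\log M)^{1-d}$. A union bound gives
$$\mathbb P(V\ge c\log M)\ge c/M,\qquad \mathbb P\big(V\le C(\log M)^{1-d}\big)\ge c/M.$$
Taking $M=\lceil e^{C't}\rceil$ with $C'$ large gives both lower bounds. ∎

## References

[AFS] M. Ang, H. Falconet, X. Sun, *Volume of metric balls in Liouville quantum gravity*, Electron. J. Probab. 25 (2020). arXiv:2001.11467.

[AKKM] S. Andres, N. Kajino, K. Kavvadias, J. Miller, *Two-sided heat kernel bounds for $\sqrt{8/3}$-Liouville Brownian motion*, arXiv:2507.13269.

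[CDP] W.-K. Chen, N. Dafnis, G. Paouris, *Improved Hölder and reverse Hölder inequalities for Gaussian random vectors*, Adv. Math. 280 (2015). arXiv:1306.2410.

[DDDF] J. Ding, J. Dubédat, A. Dunlap, H. Falconet, *Tightness of Liouville first passage percolation for $\gamma\in(0,2)$*, Publ. Math. IHÉS 132 (2020).

[DFGPS] J. Dubédat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, *Weak LQG metrics and Liouville first passage percolation*, Probab. Theory Related Fields 178 (2020). arXiv:1905.00380.

[DMS] B. Duplantier, J. Miller, S. Sheffield, *Liouville quantum gravity as a mating of trees*, Astérisque 427 (2021).

[DS] B. Duplantier, S. Sheffield, *Liouville quantum gravity and KPZ*, Invent. Math. 185 (2011).

[Du] T. Duquesne, *The packing measure of the range of super-Brownian motion*, arXiv:0810.5673.

[GM] E. Gwynne, J. Miller, *Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$*, Invent. Math. 223 (2021).

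[GP] E. Gwynne, J. Pfeffer, *KPZ formulas for the Liouville quantum gravity metric*, Trans. Amer. Math. Soc. 375 (2022).

[GS] E. Gwynne, J. Sung, *The Minkowski content measure for the Liouville quantum gravity metric*, Ann. Probab. 52 (2024). arXiv:2211.04701.

[HS] N. Holden, X. Sun, *SLE as a mating of trees in Euclidean geometry*, Comm. Math. Phys. 364 (2018).

[HY] N. Holden, Y. Yuan, *Regularity of the Schramm-Loewner evolution: up-to-constant variation and modulus of continuity*, arXiv:2211.15609.

[LG] J.-F. Le Gall, *The volume measure of the Brownian sphere is a Hausdorff measure*, arXiv:2105.05615.

[MS] J. Miller, S. Sheffield, *Liouville quantum gravity and the Brownian map II: geodesics and continuity of the embedding*, Ann. Probab. 49 (2021).

[OA] OpenAI, *An explicit exact Hausdorff gauge for SLE*, preprint (2026), github.com/openai/math.

[RV] R. Rhodes, V. Vargas, *Gaussian multiplicative chaos and applications: a review*, Probab. Surv. 11 (2014).

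[Z] D. Zhan, *An exact Hausdorff measure as natural length for SLE*, arXiv:2610.15066.
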